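\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}_2}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\out}{\mathrm{out}}

\begin{document}

\title{The parallel complexity of finding cliques in random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The greedy algorithm finds a clique of size about $\log_2 n$ in $G(n,1/2)$, one vertex at a time. We determine how far this can be parallelized by Boolean circuits of unbounded fan-in.

Our main result is that a circuit of size $S$ and depth $d$ can only find cliques of size $O(d\sqrt{\log S}+d^2\log\log n)$. A batched version of the greedy algorithm shows that the first term is optimal. In particular, polynomial-size circuits of constant depth reach cliques of size $\Theta(\sqrt{\log n})$ and no larger, far below the greedy threshold. To match the greedy algorithm up to a constant factor with polynomial size, depth $(\log n)^{1/2+o(1)}$ is necessary and sufficient. We also obtain lower bounds for finding a maximal independent set in a random graph, for coloring a random graph, and for the Ramsey search problem.
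\end{abstract}

\section{Introduction}

Finding a large clique in a random graph is one of the oldest problems in average-case complexity. With high probability,\footnote{That is, with probability $1-o(1)$ as $n\to\infty$. All logarithms are in base $2$.} the largest clique in $G(n,1/2)$ has $(2+o(1))\log n$ vertices~\cite{BE}. The greedy algorithm, which repeatedly adds a common neighbor of the vertices chosen so far, reaches $(1-o(1))\log n$ vertices~\cite{GM}. Karp~\cite{Karp} asked whether a polynomial-time algorithm can reach $(1+\epsilon)\log n$.

This paper is about the other side of the greedy threshold. Cliques with fewer than $\log n$ vertices are plentiful and easy to find, but the greedy algorithm is \emph{sequential}. Coppersmith, Raghavan, and Tompa~\cite{CRT} gave a parallel version of it, stated for independent sets, which still takes $\Theta(\log n)$ iterations~\cite{CF,CFK}. Is a long sequence of steps really needed? For instance, can a polynomial-size circuit of constant depth find a clique of size $\Omega(\log n)$? To our knowledge, no lower bound was known in this regime. Indeed, Gamarnik, Jagannath, and Wein~\cite{GJW} left open the problem of ruling out constant-depth circuits for finding cliques in dense random graphs even above the greedy threshold. We answer these questions in two steps:
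\begin{enumerate}
\item We prove a tradeoff between the size and depth of a circuit and the size of the cliques that it can find. It shows that constant depth gives only cliques of size $O(\sqrt{\log n})$ at polynomial size.
\item We show that the tradeoff is attained by running the greedy algorithm in batches. This determines the depth needed for cliques of logarithmic size up to a factor of $O(\sqrt{\log\log n})$.
\end{enumerate}

\subsection{The size--depth tradeoff}

Our circuits have the $\binom n2$ edge indicators as inputs, AND and OR gates of unbounded fan-in, and free negations. Inputs and gates are called \emph{nodes}. The \emph{size} is the number of nodes, so it is at least $n$, and the \emph{depth} is the largest number of gates on a path. There is one output for each vertex, and the circuit \emph{selects} the vertices whose output is $1$. It \emph{finds a $k$-clique} if the selected set is a clique with at least $k$ vertices. Our main result is the following.

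\begin{theorem}\label{thm:lower}
There is an absolute constant $C$ such that the following holds for all large $n$. Let $d\ge1$ and let $k$ be an integer with
\[
k\ \ge\ C\left(d\sqrt{\log S}+d^2\log\log n\right).
\]
Then every circuit of size at most $S$ and depth at most $d$ finds a $k$-clique in $G\sim G(n,1/2)$ with probability at most $2^{-k^2/(25d)}$.
\end{theorem}

The theorem extends to randomized circuits by fixing the random bits, and to independent sets by negating the inputs. The next result, which is elementary, gives the matching construction.

\begin{theorem}\label{thm:upper}
There is an absolute constant $c>0$ such that the following holds. Fix $\epsilon>0$, and let $S\ge n^3$, $d\ge 1/c$, and $k\le\min\{cd\sqrt{\log S},(1-\epsilon)\log n\}$. Then some circuit of size at most $S$ and depth at most $d$ finds a $k$-clique in $G(n,1/2)$ with high probability.
\end{theorem}

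Thus, in the range of Theorem~\ref{thm:upper}, the largest clique that can be found has order $d\sqrt{\log S}$ whenever $d\log\log n\le\sqrt{\log S}$ and $d\sqrt{\log S}\le\log n$. Several questions remain. Can the term $d^2\log\log n$ be removed? What is the optimal constant in front of $d\sqrt{\log S}$? What is the tradeoff when the edge density tends to $0$ or $1$? Note also that Theorem~\ref{thm:lower} says nothing about depth larger than $\sqrt{\log n}$, so it does not resolve Karp's question for general algorithms.

\subsection{Implications and connections to related problems}

First, at constant depth it is not possible to improve on guessing $2^{\binom k2}$ candidate sets, except for a constant factor in the exponent.

\begin{corollary}\label{cor:constant}
Fix $d$. A circuit of depth $d$ that finds a $k$-clique in $G(n,1/2)$ with probability at least $1/3$ has size $2^{\Omega(k^2)}$. In particular, polynomial size gives $k=O(\sqrt{\log n})$, and $k=\Omega(\log n)$ requires size $n^{\Omega(\log n)}$.
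\end{corollary}
\begin{proof}
Since $S\ge n$, Theorem~\ref{thm:lower} gives $k=O(\sqrt{\log S})$.
\end{proof}

Second, we obtain the depth needed to compete with the greedy algorithm.

\begin{corollary}\label{cor:depth}
Fix $0<\epsilon<1$. Let $D$ be the least depth of a circuit of size at most $S$ that finds a clique of size $\lceil\epsilon\log n\rceil$ in $G(n,1/2)$ with probability at least $1/3$.
\begin{enumerate}
\item If $n^3\le S\le n^{O(1)}$, then $D=\Omega(\sqrt{\log n/\log\log n})$ and $D=O(\sqrt{\log n})$.
\item If $n^{\log\log n}\le S\le n^{\log n}$, then $D=\Theta(\log n/\sqrt{\log S})$.
\end{enumerate}
\end{corollary}
\begin{proof}
Theorem~\ref{thm:lower} gives $D=\Omega(\min\{\log n/\sqrt{\log S},\sqrt{\log n/\log\log n}\})$, and Theorem~\ref{thm:upper} gives $D=O(\log n/\sqrt{\log S})$.
\end{proof}

By the simulation of Stockmeyer and Vishkin~\cite{SV}, the lower bound in the first statement also applies to the running time of a CRCW PRAM with polynomially many processors. Third, several other search problems inherit the lower bound.

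\begin{corollary}\label{cor:other}
The following statements hold.
\begin{enumerate}
\item A polynomial-size circuit that selects a maximal independent set of $G(n,1/2)$ with probability at least $1/2$ has depth $\Omega(\sqrt{\log n/\log\log n})$.
\item If a polynomial-size circuit of constant depth outputs a proper coloring of $G(n,1/2)$ with at most $q$ colors with probability at least $1/2$, then $q=\Omega(n/\sqrt{\log n})$.
\item A constant-depth circuit that selects, in every $n$-vertex graph, a clique or an independent set of size at least $\lfloor\frac12\log n\rfloor$ has size $n^{\Omega(\log n)}$.
\end{enumerate}
\end{corollary}
\begin{proof}
The probability that some set of at most $\frac12\log n$ vertices is a maximal independent set is at most $(n+1)^{\log n}(1-n^{-1/2})^{n/2}=o(1)$. So the first statement follows from Corollary~\ref{cor:depth}. For the second, let $k=\lfloor\min\{n/q,\log n\}\rfloor$. Testing whether at least $k$ of $n$ bits equal $1$ takes polynomial size and constant depth~\cite{AB,FKPS}. We can therefore select the first color class with at least $k$ vertices and apply Corollary~\ref{cor:constant}. For the third, on $G(n,1/2)$ one of the two outcomes has probability at least $1/2$, and Corollary~\ref{cor:constant} applies again.
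\end{proof}

For comparison, greedy coloring uses $(1+o(1))n/\log n$ colors~\cite{GM}. A different notion of rounds was studied by Feige, Gamarnik, Neeman, R\'acz, and Tetali~\cite{FGNRT}, who limit the number of edge queries but not the computation. Our circuits see the entire graph, and it is the computation that is limited.

\subsubsection{Comparison to earlier circuit lower bounds}

Small-depth lower bounds for \emph{detecting} a $k$-clique go back to Lynch~\cite{Lynch} and Beame~\cite{Beame}, who obtained size $n^{\Omega(k/d^2)}$. Rossman~\cite{Rossman} proved the depth-independent bound $\omega(n^{k/4})$ for constant $k$ and $d$, on random graphs at the threshold density. For more recent work, see Gamarnik, Mossel, and Zadik~\cite{GMZ} and Chukhin~\cite{Chukhin}. These results concern inputs on which a $k$-clique may or may not exist. In our setting there are typically $n^{\Omega(k)}$ cliques of size $k$, and any one of them will do.

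The closest work on the \emph{search} problem is that of Gamarnik, Jagannath, and Wein~\cite{GJW}. Using the overlap gap property, they show that polynomial-size circuits of depth up to about $\log n/\log\log n$ cannot find independent sets of more than half the optimal size in sparse random graphs. They explain that their argument fails for dense graphs, and ask for a lower bound there, even at constant depth. Corollary~\ref{cor:constant} provides one. It also shows that the half-optimal size $\log n$ is not where constant-depth circuits stop in the dense case. Our proof does not use the overlap gap property.

We build on several known ideas. From Beame~\cite{Beame} we take the idea of measuring complexity in vertices rather than edges, and from Rossman~\cite{Rossman} the idea of following the sensitivity to a planted clique gate by gate. Monomials that touch few vertices also appear in~\cite{Chukhin}. Our counting argument is in the spirit of Razborov's encoding proof~\cite{Razborov} of the switching lemma. The new point is that we count the sensitive sets accurately enough to detect a saving of only $k^2/d$ bits out of $\binom k2$.

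\subsection{Notation and outline}

The vertex set is $V=[n]$, and $E(K)$ denotes the set of pairs inside $K\subseteq V$. Graphs are vectors in $\F^{E(V)}$, and $x+y$ is their sum modulo $2$. All polynomials are multilinear and over $\F$. We write $L:=\log n$ and assume throughout that $n$ is large. By De Morgan's laws, we may assume that every gate is an OR of possibly negated nodes.

Section~\ref{sec:ideas} outlines the proof, and Section~\ref{sec:prelim} collects consequences of the switching lemma. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower} and Theorem~\ref{thm:upper} in Section~\ref{sec:upper}.

\section{Proof ideas}\label{sec:ideas}

\subsection{Describing a planted clique}

Let $x$ be a uniformly random graph, and let $x^K$ be obtained by adding all edges inside $K$. Let $\cK(x)$ be the family of $k$-sets $K$ such that the circuit returns $K$ on input $x^K$. The success probability is at most $2^{-\binom k2}\E|\cK(x)|$. It therefore suffices to describe each $K\in\cK(x)$, given $x$, with noticeably fewer than $\binom k2$ bits.

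Naming a vertex directly costs $\log n$ bits, which is too much. Instead we identify vertices by their effect on the circuit. Suppose that a set $U$ is already known, and that changing some of the pairs that join $J$ to $U\cup J$ changes a gate, where $J$ is minimal with this property. Then $J$ can be named with one bit for each of these pairs, plus $O(d\log\log n)$ bits per vertex (Lemma~\ref{lem:list}). Using this with $U$ equal to all known vertices would cost about $\binom k2$ bits in total. We save bits whenever $U$ can be taken smaller.

\subsection{The saving at one gate}

Say that a set is a \emph{witness} for a gate if the gate has full degree as a function of which of its vertices are planted. Let $K$ be a witness of size $\ell$ for an OR gate, and let $r$ be the size of the largest witness $T\subseteq K$ for any of its inputs. We describe $K$ as follows.
\begin{enumerate}
\item Name that input, using $\log S$ bits, and describe $T$ by induction.
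\item Reveal the remaining vertices a few at a time. As long as some are missing, the first input with value $1$ can be changed by planting. Each input has degree at most $r$, so at most $r$ vertices need to be involved.
\end{enumerate}
The $h$th vertex thus costs about $r$ bits instead of $h$, and we save about $(\ell-r)^2$ bits at this gate. Along a path of $d$ gates the increments $\ell-r$ add up to $k$. The savings are then at least of order $k^2/d$, against a cost of $O(d\log S+kd\log\log n)$. This gives the bound in Theorem~\ref{thm:lower}.

There is one difficulty. We also have to say which known vertices are involved in each step. If the step reveals many vertices, this is cheap compared to the saving. If it reveals only a few, it is not. In that case we let all pairs at the new vertices vary freely, and use the fact that a nonzero polynomial of low degree is nonzero at many points. To allow for this, we consider a slightly richer class of modifications than planting, described by short vertex labels. The labels grow by $O(\log\log n)$ bits each time we move one gate toward the inputs.

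\section{Preliminaries}\label{sec:prelim}

In this section and the next, we fix a circuit and an integer $k$ as in Theorem~\ref{thm:lower}, with $C\ge4$. If $k>4L$, then $G$ contains a $k$-clique with probability at most $n^k2^{-\binom k2}\le2^{-k^2/8}$, and we are done. We therefore assume that $k\le4L$, which implies $d\le L$ and $\log S\le L^2$. Set
\[
w:=\lceil L^4\rceil,\qquad \Gamma:=4w^2(10w)^{d+2},\qquad \rho:=\frac1{w\Gamma},\qquad \Lambda:=4w\Gamma^2 .
\]
Note that $\log\Lambda=O(d\log L)$.

\subsection{Selectors}

A \emph{selector} $\Phi$ is given by a list $g_1,\dots,g_N$ of at most $2S$ possibly negated nodes and an integer $1\le\kappa\le k$. Its value $\Phi(x)$ is the set of the first $\kappa$ indices $l$ with $g_l(x)=1$, or the set of all such indices if there are fewer. We use the following selectors. For each gate $f$, the selector $\Phi_f$ lists the inputs of $f$ and has $\kappa=1$; it determines $f$. The selector $\Phi_\out$ lists the $n$ outputs and has $\kappa=k$; it returns the first $k$ selected vertices.

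\begin{lemma}\label{lem:selector}
If $\Phi(y)\ne\Phi(z)$, then some $g$ in the list of $\Phi$ satisfies $g(y)\ne g(z)$ and has the following property: every $y'$ with $g(y')\ne g(z)$ satisfies $\Phi(y')\ne\Phi(z)$.
\end{lemma}
\begin{proof}
Let $l$ be the first index with $g_l(y)\ne g_l(z)$. Then $\Phi(z)$ has fewer than $\kappa$ elements below $l$, since otherwise $\Phi(y)=\Phi(z)$. Hence, for any $y'$ with $\Phi(y')=\Phi(z)$, we have $g_l(y')=1$ if and only if $l\in\Phi(z)$. So $g=g_l$ has the required property.
\end{proof}

A selector takes at most $(2S+1)^k$ values, and each value can be tested by one AND gate. It can therefore be encoded by at most $w$ bits, computed by a circuit of depth $d+2$ and size at most $2^{5L^3}$.

\subsection{Stability of selectors}

A \emph{$p$-restriction} leaves each variable free with probability $p$ and otherwise sets it to a uniform bit, independently. We use H{\aa}stad's switching lemma~\cite{Hastad} in the following standard form (see, e.g.,~\cite[Chapter~4]{ODonnell}).

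\begin{lemma}[Switching lemma]\label{lem:switch}
After a $p$-restriction, a DNF of width at most $w$ has decision-tree depth at least $t$ with probability at most $(5pw)^t$.
\end{lemma}

We also use that a binomial random variable with mean $\mu\ge8$ exceeds $\mu/2$ with probability at least $1/2$, by Chebyshev's inequality. The next lemma is a tail version of the known bound on the sensitivity of small-depth circuits (cf.~\cite{Boppana}).

\begin{lemma}\label{lem:shifts}
Let $\Phi$ be a selector. Let $y^1,\dots,y^M$ be graphs such that each pair is an edge in at most $w$ of them. For uniformly random $x$,
\[
\P\left(\#\{i:\Phi(x+y^i)\ne\Phi(x)\}\ge\Gamma\right)\le2^{-w/2}.
\]
\end{lemma}
\begin{proof}
Write $x=x_0+\sum_iu_iy^i$, where $x_0$ and $u\in\F^M$ are uniform and independent, and condition on $x_0$. The quantity in question is the number of sensitive coordinates at $u$ of the function $F(u):=\Phi(x_0+\sum_iu_iy^i)$.

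Each input of the circuit for $\Phi$ depends on at most $w$ coordinates of $u$. Apply $d+2$ successive restrictions to $u$, each with parameter $1/(10w)$. An OR of functions of decision-tree depth at most $w$ is a DNF of width $w$. So by Lemma~\ref{lem:switch}, applied one level at a time, all gates end up with decision-tree depth at most $w$, except with probability $2^{5L^3-w}$. In that case the restricted $F$ has decision-tree depth at most $w^2$, and hence at most $w^2$ sensitive coordinates at every point.

The combined restriction can be generated by freeing each coordinate of $u$ independently with probability $(10w)^{-(d+2)}$. If $F$ has at least $\Gamma$ sensitive coordinates at $u$, then more than $w^2$ of them are free with probability at least $1/2$. The probability in the lemma is therefore at most $2\cdot2^{5L^3-w}\le2^{-w/2}$.
\end{proof}

This implies stability under any sparse noise, even if its coordinates are dependent.

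\begin{lemma}\label{lem:noise}
Let $\Phi$ be a selector, and let $y$ be a random graph in which each pair is an edge with probability at most $\rho$. Then all but a $2^{-w/3}$ fraction of graphs $x$ satisfy $\P_y(\Phi(x+y)\ne\Phi(x))\le2/w$.
\end{lemma}
\begin{proof}
Take $M=w\Gamma$ independent copies $y^1,\dots,y^M$ of $y$, and an independent uniform $x$. Some pair is an edge in more than $w$ copies with probability at most $n^2\binom Mw\rho^w\le n^2/w!\le2^{-w/2}$. By Lemma~\ref{lem:shifts}, at least $\Gamma$ copies change $\Phi$ at $x$ with probability at most $2\cdot2^{-w/2}$. For an $x$ that violates the conclusion, the number of such copies is binomial with mean at least $2\Gamma$, so it is at least $\Gamma$ with probability at least $1/2$. The fraction of such $x$ is thus at most $4\cdot2^{-w/2}\le2^{-w/3}$.
\end{proof}

\section{The lower bound: Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

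\subsection{A useful event}

For disjoint $U,J\subseteq V$, let $\Omega(U,J)$ be the set of graphs whose edges all lie in $E(U\cup J)\setminus E(U)$. Given a selector $\Phi$ and a graph $z$, let
\[
q_z(U,J):=\P\left(\Phi(z+y)\ne\Phi(z)\right),\qquad y\text{ uniform in }\Omega(U,J).
\]
Positivity of $q_z(U,J)$ is preserved when $U$ or $J$ is enlarged, and $q_z(U,\emptyset)=0$. Call $J$ \emph{$U$-minimal} at $z$ if $q_z(U,J)>0$ and $q_z(U,J\setminus\{v\})=0$ for all $v\in J$.

\begin{lemma}\label{lem:list}
Fix a selector and a set $U$ with $|U|\le k$. All but a $2^{-w/4}$ fraction of graphs $z$ satisfy
\begin{equation}\label{eq:list}
\sum_{\substack{J\text{ is $U$-minimal at }z\\|J|=j}}q_z(U,J)\le\Lambda^j\qquad\text{for all }1\le j\le k.
\end{equation}
\end{lemma}

We postpone the proof to Section~\ref{sec:supporting}. Let $\cE$ be the set of graphs $x$ such that \eqref{eq:list} holds for all the selectors $\Phi_f$ and $\Phi_\out$, all $U$ with $|U|\le k$, and all $z$ that differ from $x$ only inside some set of at most $k$ vertices. For uniform $x$, a union bound gives
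\begin{equation}\label{eq:event}
\P(x\notin\cE)\le(S+1)(n+1)^{2k}2^{k^2}2^{-w/4}\le2^{-w/5}.
\end{equation}
Until Section~\ref{sec:finish}, we fix $x\in\cE$ and the argument is deterministic.

\subsection{Labelings and witnesses}

Let $s:=\lceil2\log k\rceil$. A \emph{layer} is a vector $(b,c,\alpha,\beta)\in\F\times\F\times\F^s\times\F^s$. An \emph{$m$-labeling} of $K\subseteq V$ gives each vertex of $K$ a bit $a$ followed by $m$ layers. Vertices outside $K$ get the all-zero label. We write $(\lambda,\xi)$ for the $(m+1)$-labeling obtained from an $m$-labeling $\lambda$ by appending a layer $\xi_v=(b_v,c_v,\alpha_v,\beta_v)$ at each $v\in K$.

Each labeling $\lambda$ defines a graph $x^\lambda$. For $m=0$, let $x^\lambda(uv)=1$ if $a_u=a_v=1$, and $x^\lambda(uv)=x(uv)$ otherwise. Recursively, let
\begin{equation}\label{eq:layer}
x^{(\lambda,\xi)}(uv):=\alpha_u\cdot\beta_v+\alpha_v\cdot\beta_u+
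\begin{cases}
x^\lambda(uv)&\text{if }b_ub_v=1\text{ or }c_uc_v=1,\\
x(uv)&\text{otherwise.}
\end{cases}
\end{equation}
The value at $uv$ depends only on $x(uv)$ and the labels of $u$ and $v$. It equals $x(uv)$ if either label is zero, or if either last layer is zero. Hence, if $\lambda|I$ denotes the restriction of $\lambda$ to $I\subseteq K$, then $x^{\lambda|I}$ agrees with $x^\lambda$ on $E(I)$ and with $x$ elsewhere.

We call $(K,\lambda)$ an \emph{$m$-witness} of size $|K|$ for a node $g$ if $K\neq\emptyset$, $\lambda$ is an $m$-labeling of $K$, and
\[
\sum_{I\subseteq K}g\big(x^{\lambda|I}\big)=1\quad\text{in }\F.
\]
Equivalently, $g(x^{\lambda|I})$ has degree $|K|$ as a polynomial in the indicator vector of $I$. Negating $g$ does not change its witnesses.

Given $(K,\lambda)$ and a node $g$, view $Q_g(\xi):=g(x^{(\lambda,\xi)})$ as a polynomial in the bits of $(\xi_v)_{v\in K}$. A monomial \emph{touches} $v$ if it contains a bit of $\xi_v$. The \emph{span} of $(K,\lambda)$ for a selector is the largest number of vertices touched by a monomial of $Q_g$, over all $g$ in its list. The span is $0$ if all these polynomials are constant.

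\begin{lemma}\label{lem:child}
Suppose that $\lambda$ is an $m$-labeling and $(K,\lambda)$ has span $r\ge1$ for $\Phi$. Then some $g$ in the list of $\Phi$ has an $(m+1)$-witness of the form $(T,(\lambda|T,\xi))$ with $T\subseteq K$ and $|T|=r$.
\end{lemma}
\begin{proof}
Choose $g$ and a monomial of $Q_g$ that touches exactly a set $T$ of size $r$. Consider $\sum_{I\subseteq T}Q_g(\xi|I)$, where $\xi|I$ is zero outside $I$. A monomial that touches exactly $T'\subseteq T$ appears in $2^{|T|-|T'|}$ terms. The sum therefore consists of the monomials that touch exactly $T$. It is a nonzero polynomial, so it equals $1$ for some $\xi$.
\end{proof}

\subsection{Revealing a few vertices at a time}

Fix a selector $\Phi$. Let $z$ be a graph, let $K_0\subseteq V$, and let $1\le r\le|K_0|$. For $0\le j\le r$, put
\[
e(j):=\binom j2+j(r-j).
\]
This is nondecreasing in $j$, because $e(j+1)-e(j)=r-j-1$. A set $J\subseteq V\setminus K_0$ of size $1\le j\le r$ is \emph{admissible} for $(z,K_0,r)$ if there is $U\subseteq K_0$ such that:
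\begin{enumerate}
\item $J$ is $U$-minimal at $z$ and $q_z(U,J)\ge2^{-e(j)}$;
\item either $U=K_0$, or $j>s$ and $|U|=r-j$.
\end{enumerate}
The next two lemmas show that admissible sets are few, and that they exist when we need them.

\begin{lemma}\label{lem:few}
Let $\Phi$ be $\Phi_\out$ or some $\Phi_f$. Let $h=|K_0|$ and $h+j\le k$, and suppose that $z$ differs from $x$ only inside $K_0$. Then the number of admissible sets of size $j$ is at most
\[
2\Lambda^j\cdot2^{\binom{h+j}2-\binom h2-j(h+j-r)/2}.
\]
\end{lemma}
\begin{proof}
Let $t:=h+j-r$, so that $e(j)=\binom{h+j}2-\binom h2-jt$. Since $x\in\cE$, each $U$ accounts for at most $2^{e(j)}\Lambda^j$ sets. If $j\le s$, there is one choice of $U$. If $j>s$, there are at most $1+\binom ht\le1+k^t\le2\cdot2^{jt/2}$ choices.
\end{proof}

\begin{lemma}\label{lem:step}
Suppose that $(K,\lambda)$ has span $r\ge1$ for $\Phi$. Let $I,K_0\subseteq K$ with $|K_0|\ge r$, and put $I_0:=I\cap K_0$ and $z:=x^{\lambda|I_0}$. If $\Phi(x^{\lambda|I})\ne\Phi(z)$, then some $J\subseteq K\setminus K_0$ is admissible for $(z,K_0,r)$.
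\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:selector} to $x^{\lambda|I}$ and $z$ to obtain $g$. For $B\subseteq I$, let $z_B$ agree with $x^\lambda$ on $E(I_0)\cup E(B)$ and with $x$ elsewhere. This is $x^{(\lambda,\xi)}$ when $b$ is the indicator of $I_0$, $c$ is the indicator of $B$, and $\alpha=\beta=0$. So $g(z_B)$ has degree at most $r$ in the indicator vector of $B$. It is not constant, since $z_\emptyset=z$ and $z_I=x^{\lambda|I}$. A minimal nonconstant monomial gives a set $B$ with $|B|\le r$ and $g(z_B)\ne g(z)$, and hence $\Phi(z_B)\ne\Phi(z)$. As $z_B+z\in\Omega(B\cap K_0,B\setminus K_0)$, we get $q_z(B\cap K_0,B\setminus K_0)>0$.

Among all $U\subseteq K_0$ and $J\subseteq K\setminus K_0$ with $|U|+|J|\le r$ and $q_z(U,J)>0$, choose a pair with $j:=|J|$ as small as possible. Enlarge $U$ within $K_0$ to size $r-j$. Then $J$ is $U$-minimal by the choice of $j$, and $q_z(U,J)\ge1/|\Omega(U,J)|=2^{-e(j)}$. If $j>s$, then $J$ is admissible.

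Suppose now that $j\le s$. Since $q_z(K_0,J)>0$, we may replace $J$ by a $K_0$-minimal subset, which we again write as $J=\{v_1,\dots,v_j\}$. It remains to show that $q_z(K_0,J)\ge2^{-e(j)}$. By Lemma~\ref{lem:selector}, there is $g'$ in the list such that
\[
P(y):=g'(z+y)+g'(z),\qquad y\in\Omega(K_0,J),
\]
is a nonzero polynomial, and $P(y)=1$ implies $\Phi(z+y)\ne\Phi(z)$. Its variables are the $y_{v_iu}$ with $i\le j$ and $u\in K_0\cup\{v_{i+1},\dots,v_j\}$.

Define $\xi$ as follows. Let $b$ be the indicator of $I_0$ and let $c=0$. Let the $i$th coordinate of $\alpha_{v_i}$ be a new variable $\tau_i$. For $u\in K_0\cup\{v_{i+1},\dots,v_j\}$, let the $i$th coordinate of $\beta_u$ be $y_{v_iu}$. Set all other bits to zero. By \eqref{eq:layer}, the graph $x^{(\lambda,\xi)}$ is obtained from $z$ by adding $\tau_iy_{v_iu}$ at each pair $v_iu$.

The substitution $y_{v_iu}\mapsto\tau_iy_{v_iu}$ sends distinct monomials of $P$ to distinct monomials. Each image touches all endpoints of the pairs in the original monomial. The result is a restriction of $Q_{g'}+g'(z)$, so each monomial of $P$ has at most $r$ endpoints. If $j'$ of them lie in $J$, then the monomial has degree at most $e(j')\le e(j)$. Finally, a nonzero polynomial of degree at most $e(j)$ equals $1$ on at least a $2^{-e(j)}$ fraction of points.
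\end{proof}

We now record a sequence of such steps. Let $T$ be a set of size $r\ge1$ with a given $m$-labeling. A \emph{trace} from this labeled set consists of:
\begin{enumerate}
\item sets $T=K_0\subset K_1\subset\dots\subset K_t$, where $t\ge0$;
\item an $m$-labeling $\lambda$ of $K_t$ that extends the given one, and a set $I\subseteq K_t$.
\end{enumerate}
We require that $K_i\setminus K_{i-1}$ is admissible for $(x^{\lambda|I\cap K_{i-1}},K_{i-1},r)$ for each $i\geq 1$. The \emph{size} of the trace is $|K_t|$. Let
\[
A:=3+\log\Lambda+(d+1)(2+2s)=O(d\log L).
\]

\begin{lemma}\label{lem:traces}
Let $\Phi$ be $\Phi_\out$ or some $\Phi_f$, let $m\le d$, and let $r\le h\le k$. The number of traces of size $h$ from a given $m$-labeled set of size $r$ is at most
\[
2^h\cdot2^{\binom h2-\binom r2-(h-r)^2/4+A(h-r)}.
\]
\end{lemma}
\begin{proof}
There are at most $2^{h-r}$ choices for the sizes $j_i:=|K_i\setminus K_{i-1}|$. Choose the sets in order, and choose the labels of their vertices and their membership in $I$ as we go. Membership contributes a factor $2^h$ in total, and each of the $h-r$ new vertices has $2^{1+m(2+2s)}$ possible labels. At step $i$, the graph $x^{\lambda|I\cap K_{i-1}}$ is already determined, so Lemma~\ref{lem:few} bounds the choices for $K_i$. Multiply these bounds, and use $t\le h-r$ and
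\[
\sum_ij_i(|K_i|-r)\ge1+2+\dots+(h-r)\ge(h-r)^2/2.\qedhere
\]
\end{proof}

\subsection{Counting witnesses}

For $i\ge0$, define
\[
\varphi_i(\ell):=\binom\ell2-\frac{\ell^2}{4(i+1)}+A\ell.
\]
On nonnegative integers, this is nondecreasing in both $i$ and $\ell$. For $i\ge1$, the Cauchy--Schwarz inequality gives $r^2/i+(h-r)^2\ge h^2/(i+1)$, and so
\begin{equation}\label{eq:phi}
\varphi_{i-1}(r)+\binom h2-\binom r2-\frac{(h-r)^2}4+A(h-r)\le\varphi_i(h).
\end{equation}

\begin{proposition}\label{prop:witness}
Let $0\le i\le d$, $m\le d+1-i$, and $1\le\ell\le k$. Every node of depth at most $i$ has at most $S^{6i}2^{\varphi_i(\ell)}$ $m$-witnesses of size $\ell$.
\end{proposition}
\begin{proof}
We use induction on $i$. If $g$ is the input for the pair $uv$, then $g(x^{\lambda|I})$ depends on $I$ only through whether $\{u,v\}\subseteq I$. Every witness therefore has $K=\{u,v\}$, and there are at most $2^{2A}=2^{\varphi_0(2)}$ of them.

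Now let $f$ be a gate of depth at most $i$, where $i\ge1$. Let $(K,\lambda)$ be an $m$-witness for $f$ of size $\ell$, and let $r$ be its span for $\Phi_f$. The function $F(I):=f(x^{\lambda|I})$ is not constant, and every $x^{\lambda|I}$ has the form $x^{(\lambda,\xi)}$. Hence $r\ge1$. By Lemma~\ref{lem:child}, some input of $f$ has an $(m+1)$-witness $(T,(\lambda|T,\xi))$ of size $r$.

We claim that some trace from $(T,\lambda|T)$ ends with $(K,\lambda)$. If a polynomial has full degree, then so does at least one of the two restrictions of any given variable. So as vertices are added to the current set $K_0$, we can decide their membership in $I$ one at a time, while keeping $F$ of full degree in the variables of $K\setminus K_0$. Start with $K_0=T$, and let $I_0\subseteq K_0$ record these decisions. While $K_0\ne K$, the restricted $F$ is not constant. Some $I$ with $I\cap K_0=I_0$ then has $F(I)\ne F(I_0)$, and thus $\Phi_f(x^{\lambda|I})\ne\Phi_f(x^{\lambda|I_0})$. Lemma~\ref{lem:step} gives an admissible subset of $K\setminus K_0$, which we add to $K_0$. This proves the claim.

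Thus $(K,\lambda)$ is determined by a node feeding into $f$, an $(m+1)$-witness of some size $r$ for that node, and a trace of size $\ell$. By the induction hypothesis, Lemma~\ref{lem:traces}, and \eqref{eq:phi}, the number of possibilities is at most
\[
\ell\cdot S\cdot S^{6(i-1)}\cdot2^\ell\cdot2^{\varphi_i(\ell)}\le S^{6i}2^{\varphi_i(\ell)},
\]
where we used $\ell\le S$ and $2^\ell\le n^4\le S^4$.
\end{proof}

\subsection{Bounding the success probability}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For a set $K$, let $x^K$ be $x$ with all pairs inside $K$ made edges. This is $x^\lambda$ for the $0$-labeling $\lambda$ with $a_v=1$ on $K$. Let
\[
\cK(x):=\{K\subseteq V:|K|=k,\ \Phi_\out(x^K)=K\}.
\]
If the circuit finds a $k$-clique in $G$, then $\Phi_\out(G)$ is a clique of size $k$. Conditioned on a given $K$ being a clique, $G$ is distributed as $x^K$ for uniform $x$. Summing over $K$,
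\begin{equation}\label{eq:plant}
\P(\text{the circuit finds a $k$-clique in }G)\le2^{-\binom k2}\,\E|\cK(x)|.
\end{equation}

Let $x\in\cE$ and $K\in\cK(x)$, and let $r$ be the span of $(K,\lambda)$ for $\Phi_\out$. If $r=0$, then $K=\Phi_\out(x^K)=\Phi_\out(x)$, so there is at most one such $K$. If $r\ge1$, Lemma~\ref{lem:child} gives a $1$-witness of size $r$ for some output, on a set $T\subseteq K$. Start with $K_0=T$. While $\Phi_\out(x^{K_0})\ne K$, apply Lemma~\ref{lem:step} with $I=K$, and add the resulting admissible set to $K_0$. This stops at the latest when $K_0=K$. We obtain a trace of some size $h\le k$ whose last set $K_t$ satisfies $\Phi_\out(x^{K_t})=K$. In particular, the trace determines $K$.

Now sum over the output node and over $1\le r\le h\le k$. By Proposition~\ref{prop:witness}, Lemma~\ref{lem:traces}, and \eqref{eq:phi},
\[
|\cK(x)|\le1+k^2\cdot S\cdot S^{6d}\cdot2^k\cdot2^{\varphi_{d+1}(k)}\le S^{6(d+1)}2^{\varphi_{d+1}(k)}.
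\]
For $x\notin\cE$ we use $|\cK(x)|\le n^k$. By \eqref{eq:event} and \eqref{eq:plant}, the success probability is at most
\[
S^{12d}\,2^{Ak-k^2/(12d)}+n^k2^{-w/5},
\]
where we used $d+1\le2d$ and $d+2\le3d$.

Since $A=O(d\log L)$ with an absolute constant, a large enough $C$ ensures that $k\ge48dA$ and $k\ge24d\sqrt{\log S}$. Both $Ak$ and $12d\log S$ are then at most $k^2/(48d)$, so the first term is at most $2^{-k^2/(24d)}$. The second term obeys the same bound, because $k\le4L$ and $w\ge L^4$. As $k^2/d\ge576\log n$, their sum is at most $2^{-k^2/(25d)}$.
\end{proof}

\subsection{Proof of the supporting lemma}\label{sec:supporting}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
Let $W$ contain each vertex of $V\setminus U$ independently with probability $\rho$, and let $y$ be uniform in $\Omega(U,W)$. For any graph $y'$, write $y'^{-v}$ for $y'$ with all edges at $v$ removed. Call $v\in W$ \emph{live} if $\Phi(z+y^{-v})\ne\Phi(z+y)$, and let $Y$ be the number of live vertices. We estimate $\E_{W,y}\binom Yj$ from both sides.

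For the upper bound, fix $(W,y)$ and let $z$ be uniform. Then $z+y$ is uniform, and each pair is an edge in at most two of the stars $y+y^{-v}$. Lemma~\ref{lem:shifts} gives $\P_z(Y\ge\Gamma)\le2^{-w/2}$. By Markov's inequality, all but an $n^k2^{-w/2}$ fraction of $z$ satisfy $\P_{W,y}(Y\ge\Gamma)\le n^{-k}$. For such $z$ and all $1\le j\le k$,
\begin{equation}\label{eq:live}
\E_{W,y}\binom Yj\le\Gamma^j+1\le2\Gamma^j.
\end{equation}

For the lower bound, fix $J\subseteq V\setminus U$ with $|J|\le k$, and condition on $J\subseteq W$. Write $y=y_J+y'$, where $y_J$ is the part of $y$ inside $U\cup J$. Then $y_J$ is uniform in $\Omega(U,J)$ and independent of $y'$. Every edge of $y'$ has an endpoint in $W\setminus J$. So each pair is an edge of $y'$, or of $y'^{-v}$ for $v\in J$, with probability at most $\rho$.

Apply Lemma~\ref{lem:noise} at each point $z+y_0$ with $y_0\in\Omega(U,J)$, for each of these at most $k+1$ noise distributions, and for each $J$. There are at most $(n+1)^k2^{2k^2}(k+1)=2^{O(L^2)}$ cases. Hence, for all but a $2^{O(L^2)-w/3}$ fraction of $z$, in every case the noise changes $\Phi$ with probability at most $2/w$. Together, the two exceptional sets of $z$ have measure at most $2^{-w/4}$. Fix $z$ outside both.

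Let $J$ be $U$-minimal at $z$, with $|J|=j\le k$. With probability $\rho^jq_z(U,J)$, we have $J\subseteq W$ and $\Phi(z+y_J)\ne\Phi(z)$. Given this, with probability at least $1-2(j+1)/w\ge1/2$ we have
\[
\Phi(z+y)=\Phi(z+y_J)\qquad\text{and}\qquad\Phi(z+y^{-v})=\Phi(z+y_J^{-v})\quad\text{for all }v\in J.
\]
Since $y_J^{-v}\in\Omega(U,J\setminus\{v\})$, minimality gives $\Phi(z+y_J^{-v})=\Phi(z)$. All vertices of $J$ are then live. Summing over the $U$-minimal sets $J$ of size $j$ and using \eqref{eq:live}, we obtain $\frac12\rho^j\sum_Jq_z(U,J)\le2\Gamma^j$. Therefore $\sum_Jq_z(U,J)\le4(w\Gamma^2)^j\le\Lambda^j$.
\end{proof}

\section{The greedy algorithm in batches: Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\sigma:=\lfloor\sqrt{\log S}/3\rfloor$ and $R:=\lceil L\rceil^2$. We build the clique in $\lceil k/\sigma\rceil$ rounds. Consider a round that starts with $h$ vertices and adds $j:=\min\{\sigma,k-h\}$ more. Reserve for it a fresh block of vertices, divided into $j$ groups. Each group consists of $2^jR$ cells, and each cell consists of $2^hR$ vertices. All rounds together use at most $k^2R^22^k\le n$ vertices. The round has two steps.
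\begin{enumerate}
\item In each cell, choose as \emph{candidate} the first common neighbor of the current clique.
\item Among all ways of picking one cell from each group, take the first whose candidates are pairwise adjacent, and add these candidates to the clique.
\end{enumerate}

Earlier rounds depend only on pairs inside earlier blocks. So a given cell has no candidate with probability $(1-2^{-h})^{2^hR}\le e^{-R}$. The candidates do not depend on the pairs inside the block. Going through the groups in order, a group has no candidate adjacent to those already picked with probability at most $(1-2^{-j})^{2^jR}\le e^{-R}$. By a union bound, all rounds succeed with probability at least $1-2ne^{-R}$.

Represent the current clique by its indicator vector. A constant-depth circuit with $O(n^2)$ gates marks the candidates and decides, for each pair of cells, whether their candidates are adjacent. The second step examines $(2^jR)^j\le2^{2\sigma^2}\le S^{2/9}$ tuples of cells, using $O(1)$ gates per tuple and constant depth. The total size is $O(L(n^2+S^{2/9}))\le S$. The number of rounds is at most $4cd+1\le5cd$, so the depth is at most $d$ if $c$ is small enough.
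\end{proof}

\end{document}
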